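\documentclass[a4paper,10pt]{amsart}
\usepackage{amsmath,amssymb}
\swapnumbers
\theoremstyle{plain}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{corollary}[subsection]{Corollary}
\newenvironment{demo}[1]{\par\smallskip\noindent{\bf #1.}}{\par\smallskip}
\let\on=\operatorname
\let\ep=\varepsilon
\newcommand{\R}{\mathbb R}
\newcommand{\rf}[1]{\thetag{\ref{#1}}}
\newcommand{\rff}[2]{\thetag{\ref{#1}.#2}}
\allowdisplaybreaks

\title[Analytic and quasianalytic Hilbert manifolds]
{The Embedding Theorem for Real Analytic and Quasianalytic Hilbert Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $C^M$ be a Denjoy--Carleman class with a log-convex weight sequence of
moderate growth. It may be quasianalytic, and it may be the real analytic class.
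We prove that every separable $C^M$-manifold modelled on infinite dimensional
Hilbert space is $C^M$-diffeomorphic to an open subset of Hilbert space.
So the Morrey--Grauert embedding theorem holds for Hilbert manifolds, and
homotopy equivalent $C^M$ Hilbert manifolds are $C^M$-diffeomorphic.
As applications we obtain fine approximation of smooth mappings and sections,
and the solution of the additive Cousin problem.
\end{abstract}

\maketitle

A manifold whose chart changes are real analytic, or lie in a quasianalytic
Denjoy--Carleman class, has no partitions of unity of its own class. So it is
not evident that it carries any global functions besides the constants.
For finite dimensional real analytic manifolds this difficulty was overcome by
Morrey \cite{Morrey} in the compact case and by Grauert \cite{Grauert} in
general: they embed analytically into Euclidean space. The proofs use elliptic
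equations and Stein theory, and both depend on local compactness.

For manifolds modelled on separable Hilbert space $H$ the smooth theory has been
complete since 1970. By the work of Burghelea and Kuiper \cite{BK}, Moulis
\cite{Moulis68}, and Eells and Elworthy \cite{EE}, they are open subsets of $H$
and are classified by their homotopy type. Henderson \cite{Henderson} proved the
topological counterpart. The real analytic theory has dealt with manifolds which
are given inside a linear space. Analytic approximation on open subsets of $H$
goes back to Kurzweil \cite{Kurzweil}; for control of the first derivative see
\cite{AFK} and the recent preprint of Wang \cite{Wang}, which also constructs
analytic diffeomorphisms of such sets. Patyi and Simon \cite{PS}, following work
of Lempert \cite{Lempert}, proved Cartan's Theorem~B for analytic submanifolds.
As far as we know, it has remained open whether an abstract real analytic
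Hilbert manifold embeds, and even whether it must have a non-constant analytic
function.

Kriegl, Michor, and Rainer \cite{KMR} developed the calculus of quasianalytic
mappings and manifolds in infinite dimensions. In \cite[5.1]{KMR} they asked,
for finite dimensional manifolds, for a counterpart of Grauert's results.
Our subject is the infinite dimensional problem, and we solve it for the real
analytic class and all Denjoy--Carleman classes $C^M$ of moderate growth at once,
see \rf{open} and \rf{class}:
{\it Every separable metrizable $C^M$-manifold modelled on $H$ is
$C^M$-diffeomorphic to an open subset of $H$, and also to a closed submanifold of
$H$. Every homotopy equivalence between two such manifolds is homotopic to a
$C^M$-diffeomorphism.}
Hence each topological Hilbert manifold has exactly one real analytic structure,
and exactly one $C^M$-structure, up to isomorphism. For nuclear Fr\'echet model
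spaces there is no such embedding theorem, see \rf{example}. We leave open the
case of general Banach model spaces, and whether moderate growth is needed.

The method is an alternating procedure in the spirit of H.~A.~Schwarz.
We keep one local function on each ball of a countable cover. In each step we
choose a ball, extend its function to a larger ball, and let it overwrite its
neighbours through a Gaussian cutoff. This lowers the mismatch between the local
functions to $e^{-N}$ on the chosen ball and raises their $C^M$-norms to
$e^{CN}$. If $N$ grows geometrically and each ball is chosen periodically, then
an inequality of Bernstein type makes the process converge. The cover need not
be locally finite.

The main difficulty is the extension. There is no convolution on $H$, and uniform
smoothing is impossible in general \cite{NS}, so we cannot afford to lose anything
in the constant $\rho$ of the $C^M$-estimates. We extend by linear combinations of
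compositions, as in the reflection method of Hestenes \cite{Hestenes}; bounded
mappings close to the identity were used in place of bump functions by Belitskii
and Rayskin \cite{BR}. The point of \rf{extension} is that our inner mappings
contract in a sense which controls all derivatives and survives changes of chart.
Unless the class is real analytic, the margin of contraction tends to zero. We then
need charts which are closer and closer to one flat structure, and these are
obtained from the theorem of Eells and Elworthy.

\section{Weight sequences and majorants}

\subsection{Denjoy--Carleman mappings}\label{weights}
Throughout, $M=(M_k)$ is a weight sequence of moderate growth as in
\cite[1.1]{KMR}. That is, for some $K\ge1$,
\[
M_0=1\le M_1,\qquad M_k^2\le M_{k-1}M_{k+1},\qquad M_{j+k}\le K^{j+k}M_jM_k .
\]
The sequence $\mu_k:=M_k^{1/k}\ge 1$ is increasing and $\mu_{2k}\le K\mu_k$.
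With $\beta:=\log_2K$ we get
\begin{equation*}\tag{1}
\mu_N\le K(N/k)^\beta\mu_k\qquad\text{for }1\le k\le N.
\end{equation*}
A smooth mapping $f$ between open subsets of Banach spaces is $C^M$ if each point
has a neighbourhood on which $\|f^{(k)}(x)\|\le C\rho^kk!M_k$ for some $C,\rho$ and
all $k$. If this fails near a point, then it fails along a convergent sequence.
So it is the same to ask for such estimates on compact sets, as is done in
\cite[1.10]{KMR}. The class $C^M$ contains the real analytic mappings, is stable
under composition, and satisfies the inverse function theorem \cite{Yamanaka}.
If $(\mu_k)$ is bounded, then $C^M$ is the real analytic class, and we take $M_k=1$.
Thus {\it either $\mu_k=1$ for all $k$, or $\mu_k\to\infty$}.

\subsection{Hilbert manifolds}\label{smooth}
Let $H=\ell^2$, over $\R$, with standard basis $(e_n)$. By $Y$ we denote a Banach
space. A {\it $C^M$ Hilbert manifold} is a separable metrizable space with an atlas
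of $H$-valued charts whose chart changes are $C^M$. We use the following known
results.
\begin{enumerate}
\item[(1)] Every smooth Hilbert manifold is smoothly diffeomorphic to an open
subset of $H$ \cite{EE}.
\item[(2)] Every homotopy equivalence between smooth Hilbert manifolds is homotopic
to a smooth diffeomorphism \cite{BK,Moulis68,EE}.
\item[(3)] Every topological Hilbert manifold is homeomorphic to an open subset of
$H$ \cite{Henderson}.
\end{enumerate}
A Hilbert manifold $X$ has smooth partitions of unity and hence a smooth Riemann
metric. The {\it fine $C^1$-topology} on $C^\infty(X,Y)$ has the basic neighbourhoods
\[
\{\tilde F:\|\tilde F-F\|+\|d\tilde F-dF\|\le\ep\text{ on }X\},\qquad
\ep:X\to(0,\infty)\text{ continuous}.
\]
It does not depend on the metric.

\begin{lemma}\label{diffeo}
Let $U\subseteq H$ be open and $\delta(x):=\min\{1,\on{dist}(x,H\setminus U)\}$.
If $g:U\to H$ is smooth with $\|g(x)-x\|\le\delta(x)/10$ and $\|g'(x)-I\|\le1/2$,
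then $g$ is a diffeomorphism of $U$ which is homotopic to the identity.
\end{lemma}

\begin{demo}{Proof}
The segment from $x$ to $g(x)$ lies in $U$. Let $y\in U$. Since $\delta$ is
$1$-Lipschitz, each solution of $g(x)=y$ lies in the closed ball of radius
$\delta(y)/9$ about $y$, and $x\mapsto y+x-g(x)$ is a contraction of this ball
into itself. So $g$ is bijective. Its derivative is invertible.
\qed\end{demo}

\subsection{Majorants}\label{major}
For a smooth mapping $g$ between open subsets of Banach spaces, $k\ge1$, and $t\ge0$
put
\[
[g]_{x,k}(t):=\sum_{j=1}^k\frac{\|g^{(j)}(x)\|}{j!}\,t^j,\qquad
\{g\}_{x,k}(t):=\sum_{j=2}^k\frac{\|g^{(j)}(x)\|}{j!}\,t^j .
\]
We omit indices which are clear from the context. The formulas of Fa\`a di Bruno and
Leibniz give, for composites and for bilinear products of norm at most $1$,
\begin{align*}
[g\circ h]&\le[g]\circ[h],&
\{g\circ h\}&\le\|g'\|\,\{h\}+\{g\}\circ[h],\tag{1}\\
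\|gh\|+[gh]&\le(\|g\|+[g])(\|h\|+[h]),&
\{gh\}&\le\|g\|\{h\}+\|h\|\{g\}+[g][h].\tag{2}
\end{align*}
Suppose that $\|g'(x)^{-1}\|\le a\le3/2$, that $\{g\}_{x,k}(t)\le\eta t^2$ for
$t\le2t_0$, and that $12\eta t_0\le1$. Then the local inverse satisfies
\begin{equation*}\tag{3}
[g^{-1}]_{g(x),k}(t)\le a(1+4\eta t)\,t\le2t\qquad\text{for }t\le t_0 .
\end{equation*}
Indeed, $[g^{-1}]_1(t)\le at$, and comparing Taylor coefficients in
$g\circ g^{-1}=\on{Id}$ gives
$[g^{-1}]_{j+1}(t)\le a\bigl(t+\{g\}_k([g^{-1}]_j(t))\bigr)$ for $j<k$.
So \thetag{3} follows by induction.

Finally, let $\|g^{(j)}(x)\|\le\rho^jj!M_j$ for $j\ge1$. Since
$M_j\le K^jM_2\,\mu_k^{j-2}$ for $2\le j\le k$, there is a constant $C$, depending
only on $\rho$ and $M$, with
\begin{equation*}\tag{4}
[g]_{x,k}(t)\le Ct,\qquad\{g\}_{x,k}(t)\le Ct^2\qquad\text{for }t\le1/(C\mu_k).
\end{equation*}

\subsection{Gaussian smoothing}\label{gauss}
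For bounded measurable $G:\R^d\to Y$ and $0<s\le1$, let $G_s$ be the convolution of
$G$ with $(\pi s^2)^{-d/2}e^{-|y|^2/s^2}$. It is entire, and
$\|G_s(y)\|\le e^{|\on{Im}y|^2/s^2}\sup\|G\|$. If all derivatives of $G$ are
bounded, then for each fixed $m$ we have, on $\R^d$,
\begin{equation*}\tag{1}
\|G_s^{(m)}-G^{(m)}\|\le Cs^2,\qquad
\|G_s^{(j)}\|\le C^{j+1}j!\,s^{m-j}\quad\text{for }j\ge m,
\end{equation*}
by Taylor's formula and Cauchy's inequalities. If $G$ has compact support, then
\begin{equation*}\tag{2}
\|G_s(y)\|\le Cs^{-d}\exp\bigl(s^{-2}(|\on{Im}y|^2-\on{dist}(\on{Re}y,\on{supp}G)^2)\bigr).
\end{equation*}

\section{Approximation by elementary mappings}

The arguments of this section are adaptations of those of Moulis \cite{Moulis71}
and Whitney \cite{Whitney}. For results of the type \rf{whitney} see also
\cite{Kurzweil,AFK,Wang}. We give proofs because the shape of the approximants
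matters later.

\subsection{Elementary mappings}\label{elem}
Let $X$ be a $C^M$ Hilbert manifold. We call $F:X\to Y$ {\it elementary} if near
each point
\[
F(x)=G(u(x))\,v(x),
\]
where $u$ is a $C^M$-mapping into some $\R^d$, $v$ is a $C^M$-mapping into a Hilbert
space $V$, and $G:\R^d\to L(V,Y)$ is smooth with compact support. Thus the failure
of $F$ to be $C^M$ is confined to finitely many variables. For $x\in H$ put
$u_d(x):=(\|x\|^2,x_1,\dots,x_d)$.

\begin{lemma}[cf.\ \cite{Moulis71}]\label{moulis}
The elementary mappings are dense in $C^\infty(X,Y)$ for the fine $C^1$-topology.
If $X$ is an open subset of $H$, then those with local representations of the form
$G(u_d(x))(1,x)$ are dense.
\end{lemma}

\begin{demo}{Proof}
Choose a smooth $\lambda:\R\to[0,1]$ with $\lambda=0$ on $(-\infty,1]$, $\lambda=1$ on
$[4,\infty)$, and $|\lambda'|\le1/2$. Let $Q_nh:=\sum_{m\ge n}h_me_m$, and for
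$\delta>0$ let
\[
\Phi_\delta(h):=\sum_n\lambda(\|Q_nh\|^2/\delta^2)\,h_ne_n .
\]
Locally this sum is finite and is a smooth function of some $u_d(h)$. Clearly
$\|\Phi_\delta(h)\|\le\|h\|$. If $n_0$ is the first index with
$\|Q_{n_0}h\|<2\delta$, then $\lambda=1$ and $\lambda'=0$ in all terms with $n<n_0$.
Hence
\[
\|\Phi_\delta(h)-h\|\le2\delta,\qquad
\|\Phi_\delta'(h)\|\le1+\tfrac12\cdot4\delta\cdot\delta^{-2}\cdot2\delta=5 .
\]

Let $F$ and $\ep$ be given. Choose $C^M$-charts $\phi_j$ from $V_j\subseteq X$ onto
$\{\|h\|<3\}$, $j\ge1$, and constants $\ep_j,b_j>0$ as follows. The sets
$\{\|\phi_j\|<1\}$ cover $X$, and the sets $\{\|\phi_j\|\le2\}$ are closed in $X$.
On $V_j$ we have $\ep\ge\ep_j$ and $\|d\phi_j\|\le b_j$. The derivative of
$F_j:=F\circ\phi_j^{-1}$ oscillates by at most $\ep_j/(12b_j)$. Small balls in any
chart, rescaled, will do, since the last condition is invariant under rescaling.
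Put $\theta_j:=1-\lambda(\|\phi_j\|^2)$, extended by $0$, and
$\psi_j:=\theta_j\prod_{i<j}(1-\theta_i)$. This is a locally finite partition of
unity, and each $d\psi_j$ is bounded. Let
\[
\tilde F_j(h):=F_j(\Phi_{\delta_j}(h))+F_j'(0)(h-\Phi_{\delta_j}(h)),\qquad
\tilde F:=\sum_j\psi_j\cdot(\tilde F_j\circ\phi_j).
\]
Then $\tilde F$ is elementary, $\|\tilde F_j-F_j\|\le\delta_j\ep_j/b_j$, and
$\|\tilde F_j'-F_j'\|\le\ep_j/(2b_j)$. If we take $\delta_j$ with
$(1+\sup\|d\psi_j\|)\,\delta_j/b_j\le2^{-j-1}$, then
$\|\tilde F-F\|+\|d\tilde F-dF\|\le\ep$.

If $X$ is open in $H$, take $\phi_j(x)=(x-c_j)/s_j$, where $c_j$ has only finitely
many non-zero coordinates. Then $\|\phi_j(x)\|^2$ is an affine function of some
$u_d(x)$, and $\tilde F$ has the special form.
\qed\end{demo}

\begin{proposition}\label{whitney}
For open $U\subseteq H$ the real analytic mappings are dense in $C^\infty(U,Y)$ for
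the fine $C^1$-topology.
\end{proposition}

\begin{demo}{Proof}
Let $F$ and $\ep$ be given. By \rf{moulis} we may assume that $F$ is locally of the
form $G(u_d(x))(1,x)$. Call a mapping $H\to Y$ {\it special} if it is given on all of
$H$ by one such formula, with $G$ smooth. Choose $\ell_i(x)=\|x-c_i\|^2/s_i^2$,
$i\ge1$, with finitely supported $c_i$, such that the balls $V_i=\{\ell_i<1\}$
cover $U$ and $\{\ell_i\le2\}\subseteq U$. We also require that on $\{\ell_i\le2\}$
the function $\ep$ has a positive lower bound and $F$ is given by one formula.
We regard $\ell_i$ also as an affine function of $u_d$, for large $d$. Let $a_i$ be
the norm of its linear part; it does not depend on $d$.

Take smooth $\lambda_j:\R\to[0,1]$ equal to $1$ on $(-\infty,2-2^{-j}]$ and to $0$ on
$[2-2^{-j-1},\infty)$. Put $\theta_{-1}=\theta_0=0$, $W_0=\emptyset$, and
\[
\theta_j:=1-\prod_{i\le j}(1-\lambda_j(\ell_i)),\qquad
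W_j:=\bigcup_{i\le j}\{\ell_i\le2-2^{-j}\}\qquad(j\ge1).
\]
Then $\theta_j=1$ on $W_j$, $\theta_j=0$ off $W_{j+1}$, and $\theta_jF$ is special.
We construct special entire mappings $\Gamma_j$ recursively. Let
$R_j:=F-\Gamma_1-\dots-\Gamma_j$ and
\[
\Psi_j:=(1-\theta_{j-2})\,\theta_jR_{j-1}=(\theta_j-\theta_{j-2})R_{j-1}.
\]
This mapping is special and has bounded support. So
$\Psi_j(x)=G(u_d(x))(1,x)$, where $G$ has compact support and vanishes on
$\{\ell_i\le3/2\}\subseteq\R^{d+1}$ for all $i\le j-2$. Put
$\Gamma_j(x):=G_s(u_d(x))(1,x)$. As $s\to0$, the error $E_j:=\Psi_j-\Gamma_j$ and its
derivative tend to $0$ uniformly on $W_j$.

Each $V_i$ has a bounded open neighbourhood $\tilde V_i$ in the complexification of
$H$ on which $\ell_i(\on{Re}u_d)<1$ and $|\on{Im}u_d|<1/(4a_i)$ for all large $d$.
There $\on{Re}u_d$ has distance at least $1/(2a_i)$ from $\on{supp}G$, if $i\le j-2$.
By \rff{gauss}{2} we can therefore choose $s$ with
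\begin{gather*}
\|\Gamma_j\|\le2^{-j}\quad\text{on }\tilde V_i\text{ for }i\le j-2,\\
(1+\sup\|d\theta_{j-1}\|)(\|E_j\|+\|dE_j\|)\le2^{-j}\inf_{W_j}\ep\quad\text{on }W_j.
\end{gather*}
Then $\Gamma:=\sum\Gamma_j$ is real analytic on $U$. We have
$R_j=(1-\theta_j+\theta_{j-2})R_{j-1}+E_j$. At a point of $W_j\setminus W_{j-1}$ this
gives the following identities of $1$-jets: $R_j=E_j$,
$R_{j+1}=\theta_{j-1}E_j+E_{j+1}$, and $R_m=R_{m-1}+E_m$ for $m\ge j+2$. So
$F-\Gamma=\theta_{j-1}E_j+\sum_{m>j}E_m$ there, and
$\|F-\Gamma\|+\|dF-d\Gamma\|\le\ep$.
\qed\end{demo}

\section{Preparing the embedding theorem: Charts and extension operators}

In this section and the next, $X$ is a fixed $C^M$ Hilbert manifold. We put
$T:=100$, and $c$ stands for absolute constants. The number $0<\eta\le1/100$ is an
absolute constant, fixed so small that the finitely many conditions of the form
$c\eta\le1$ which occur below are satisfied.

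\subsection{Flat coordinates}\label{flat}
By \rff{smooth}{1}, \rf{moulis}, and \rf{diffeo} there is an {\it elementary} smooth
diffeomorphism $\Theta$ from $X$ onto an open set $U\subseteq H$. We use it to
identify $X$ with $U$. Distances, balls, and first derivatives $g'(x)$ on $X$ refer
to the linear structure of $H$, but `$C^M$' always refers to the given atlas of $X$.

Choose $C^M$-charts $\phi_a$ and a locally finite cover of $X$ by closed sets $K_a$,
each contained in the domain of $\phi_a$. For every $x$ choose $a$ with $x\in K_a$,
and put
\[
\pi_x(h):=\phi_a^{-1}\bigl(\phi_a(x)+\phi_a'(x)h\bigr)\qquad\text{for $h\in H$ near }0.
\]
Then $\pi_x(0)=x$ and $\pi_x'(0)=I$. Near a point $x_0$ only the finitely many $a$
with $x_0\in K_a$ occur. Hence, if $g$ is $C^M$ near $x_0$, there is a $\rho$ with
\begin{equation*}\tag{1}
\|(g\circ\pi_x)^{(j)}(0)\|\le\rho^jj!M_j\qquad\text{for all $j\ge1$ and all $x$ near }x_0.
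\end{equation*}
Given a function $r:U\to(0,1]$ we write $\kappa_x(h):=\pi_x(r(x)h)$ and
$B_p(s):=\{x\in H:\|x-p\|<s\,r(p)\}$.

\begin{lemma}\label{charts}
There is an $\eta$-Lipschitz function $r:U\to(0,1]$ with the following property.
For each $p\in U$ we have $B_p(30)\subseteq U$, and for each $0<\ep\le1$ there is a
$C^M$-mapping $w=w_{p,\ep}:B_p(30)\to H$ with $w(p)=0$ such that, for all
$x\in B_p(30)$ and $k\ge1$,
\begin{gather*}
\|r(p)\,w'(x)-I\|\le\eta\ep,\tag{1}\\
\{w\circ\kappa_x\}_{0,k}(t)\le\eta t^2\qquad\text{for }t\le4T\min(\ep,1/\mu_k).\tag{2}
\end{gather*}
\end{lemma}

\begin{demo}{Proof}
Let $x_0\in U$. Write $\Theta=G(u)v$ near $x_0$ and put $\Theta_s:=G_s(u)v$, which is
$C^M$. By \rff{gauss}{1} with $m=2$ we have $[G_s](t)\le Ct$ and $\{G_s\}(t)\le Ct^2$
for $t\le s/C$. By \rff{flat}{1}, the estimates \rff{major}{4} hold for $u\circ\pi_x$
and $v\circ\pi_x$. Now \rff{major}{1}, \rff{major}{2}, and \rff{gauss}{1} give a
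neighbourhood $V$ of $x_0$ and $C\ge1$ such that, for $x\in V$, $0<s\le1$, and
$k\ge1$,
\[
\|\Theta_s'(x)-I\|\le Cs,\qquad
\{\Theta_s\circ\pi_x\}_{0,k}(t)\le Ct^2\quad\text{for }t\le\min(s,1/\mu_k)/C .
\]
Choose $\delta(x_0)>0$ with $\sqrt{\delta(x_0)}\le\eta/(8TC)$ such that $V$ contains
the ball of radius $\delta(x_0)$ about $x_0$. Put
\[
r(x):=\eta\,\sup_{x_0\in U}\bigl(\delta(x_0)-\|x-x_0\|\bigr).
\]
This function is positive and $\eta$-Lipschitz on $U$. Since $30\eta<1/2$, each
$B_p(30)$ lies in one of the balls just chosen. For that ball $r(p)\le\delta(x_0)$,
and $r\le2r(p)$ on $B_p(30)$. Let $s:=\ep\sqrt{r(p)}$ and
$w:=(\Theta_s-\Theta_s(p))/r(p)$. Then \thetag{1} holds. For $t$ as in \thetag{2} we
have $r(x)t\le\min(s,1/\mu_k)/C$, and so
$\{w\circ\kappa_x\}_{0,k}(t)\le Cr(x)^2t^2/r(p)\le\eta t^2$.
\qed\end{demo}

\subsection{The cover and the norms}\label{norms}
Choose points $p_l$, $l\ge1$, such that the balls $B_{p_l}(1/4)$ cover $X$. We write
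\[
r_l:=r(p_l),\quad B_l(s):=B_{p_l}(s),\quad\Omega_l:=B_l(6),\quad z_l:=w_{p_l,1}.
\]
On $B_l(30)$ we have $|r/r_l-1|\le30\eta$. Consequently
\begin{equation*}\tag{1}
\Omega_i\cap\Omega_l\ne\emptyset\implies\Omega_i\subseteq B_l(20).
\end{equation*}
Let $w=w_{p_l,\ep}$. By \rff{charts}{1}, $r_lw$ differs from the identity by an
$\eta$-Lipschitz mapping. So $w$ is a $C^M$-chart, and for $s\le30$ the set
$w(B_l(s))$ lies between the open balls about $0$ of radii $(1-\eta)s$ and
$(1+\eta)s$.

For a smooth mapping $g$ whose domain or target is $X$, let $\langle g\rangle_{x,k}$
be the majorant $[\quad]_k$ taken after composing with $\kappa_x$ in the domain and
with $\kappa_{g(x)}^{-1}$ in the target, respectively. In a composite the $\kappa$'s
cancel, so the rules \rff{major}{1} and \rff{major}{2} remain valid. From \rf{charts}
and \rff{major}{3} we get, for $x\in B_l(30)$ and $t\le2T\min(\ep,1/\mu_k)$,
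\begin{equation*}\tag{2}
\begin{aligned}
\langle w\rangle_{x,k}(t)&\le\frac{r(x)}{r_l}\,(1+c\eta\ep)\,t\le2t,\\
\langle w^{-1}\rangle_{w(x),k}(t)&\le\frac{r_l}{r(x)}\,(1+c\eta\ep)\,t\le2t .
\end{aligned}
\end{equation*}
For a smooth $Y$-valued mapping $f$ on an open subset of $X$ and an integer $N\ge1$
we define
\[
\|f\|_N:=\sup_x\,\sup_{k\ge N}\bigl(\|f(x)\|+\langle f\rangle_{x,k}(T/\mu_k)\bigr).
\]
These norms are submultiplicative and decrease in $N$. By \thetag{2}, for $f$ defined
near $x\in B_l(30)$,
\begin{equation*}\tag{3}
[f\circ w^{-1}]_{w(x),k}\bigl(T/(2\mu_k)\bigr)\le\|f\|_N
\qquad\text{if $k\ge N$ and }\mu_k\ge1/\ep .
\end{equation*}

\begin{lemma}\label{sigma}
Let $\ep=1$, or let $\ep>0$ be sufficiently small. Then there is a smooth function
$\nu:H\to[\ep,1]$ such that $\sigma(h):=(1-\nu(h))h$ satisfies, for $\|h\|\le21$:
\begin{enumerate}
\item[(1)] $\|\sigma(h)\|\le4$, and $\nu(h)\le2\ep$ if $\|h\|\le3$.
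\item[(2)] $[\sigma]_{h,k}(t)\le(1-\nu(h)/2)\,t$ for all $k$ and all $t\le2T\ep$.
\end{enumerate}
\end{lemma}

\begin{demo}{Proof}
For $\ep=1$ take $\nu=1$. Otherwise choose a smooth concave non-decreasing function
$\tau:[0,\infty)\to[0,4]$ which is constant on $[5,\infty)$, with $\tau(y)=y$ for
$y\le3$ and $\tau(y)<y$ for $y>3$. Define $\lambda:\R\to(0,1]$ by
$\lambda(y^2)=\tau(y)/y$ for $y>0$, and $\lambda=1$ on $(-\infty,9]$. Let
$\sigma_0(h):=\lambda(\|h\|^2)h$. At $y=\|h\|$ the symmetric operator $\sigma_0'(h)$ has
the eigenvalues $\tau(y)/y$ and $\tau'(y)\in[0,\tau(y)/y]$. Hence, with $\lambda$ and
its derivatives evaluated at $\|h\|^2\le21^2$,
\[
\|\sigma_0(h)\|\le4,\qquad\|\sigma_0'(h)\|\le\lambda,\qquad
\|\sigma_0''(h)\|\le c\,(|\lambda'|+|\lambda''|).
\]
Put $\nu_0:=1-(1-\ep)\lambda\ge\max(\ep,1-\lambda)$. The function
$|\lambda'|+|\lambda''|$ vanishes where $\lambda=1$. By compactness of $[0,21^2]$ it
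follows that $\ep\|\sigma_0''\|=o(\nu_0)$ as $\ep\to0$. Here and below all
estimates are uniform for $\|h\|\le21$.

Let $s:=\ep^{2/3}$ and $\nu(h):=1-(1-\ep)\lambda_s(\|h\|^2)\in[\ep,1]$. By
\rff{gauss}{1} we have $\nu=\nu_0+o(\ep)$, and $\sigma-(1-\ep)\sigma_0$ is $o(\ep)$
together with its first two derivatives. This gives \thetag{1}. By \rff{gauss}{1}
with $m=3$, the terms of degree at least $3$ in $[\sigma]_{h,k}(t)$ add up to at most
$Ct^3$ for $t\le s/C$. This range includes $t\le2T\ep$ when $\ep$ is small. For such
$t$,
\[
[\sigma]_{h,k}(t)\le t\bigl(1-\nu_0+o(\ep)+T\ep\|\sigma_0''\|+4CT^2\ep^2\bigr)
=t\,(1-\nu_0+o(\nu_0)),
\]
and \thetag{2} follows.
\qed\end{demo}

\begin{proposition}[Extension operators]\label{extension}
There is an $N_*$ such that for all $l$ and all $N\ge N_*$ there is a linear operator
$E=E_{l,N}:C^\infty(\Omega_l,Y)\to C^\infty(B_l(20),Y)$ with
\[
\|Ef\|_N\le e^{5N}\|f\|_N,\qquad
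\|Ef(x)-f(x)\|\le e^{-2N}\|f\|_N\quad\text{for }x\in B_l(2).
\]
\end{proposition}

\begin{demo}{Proof}
Put $\ep:=1/\mu_N$. By \rf{weights}, lemma \rf{sigma} applies for all large $N$.
Let $w:=w_{p_l,\ep}$ and
\[
\sigma_\zeta(h):=\zeta h+(1-\zeta)\sigma(h)=h-(1-\zeta)\nu(h)h,\qquad
S_\zeta:=w^{-1}\circ\sigma_\zeta\circ w .
\]
For $0\le\zeta\le1/21$ and $\|h\|\le21$ we have $\|\sigma_\zeta(h)\|\le5$. So $S_\zeta$
maps $B_l(20)$ into $\Omega_l$.

\smallskip\noindent
{\bf Claim.} {\it For these $\zeta$ we have $\langle S_\zeta\rangle_{x,k}(t)\le t$
whenever $x\in B_l(20)$, $k\ge N$, and $t\le T/\mu_k$.}

Let $y:=S_\zeta(x)$ and $\nu:=\nu(w(x))\ge\ep$. By \rff{sigma}{2} we have
$[\sigma_\zeta]_{w(x),k}(t')\le(1-\nu/4)t'$ for $t'\le2T\ep$. We combine this with both
lines of \rff{norms}{2}; all intermediate arguments are at most
$2T/\mu_k\le2T\ep$. This gives
\[
\langle S_\zeta\rangle_{x,k}(t)\le\frac{r(x)}{r(y)}\,(1+c\eta\ep)^2(1-\nu/4)\,t .
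\]
Moreover $\|x-y\|\le2r_l\|w(x)-w(y)\|\le42\,r_l\nu$. Since $r$ is $\eta$-Lipschitz,
$r(x)/r(y)\le1+c\eta\nu$. So the factor in front of $t$ is at most
$(1+c\eta\nu)^3(1-\nu/4)\le1$, and the claim is proved.

It follows that $\|f\circ S_\zeta\|_N\le\|f\|_N$. For $0\le j<N$ put
$\zeta_j:=j/(21N)$, and define
\[
Ef:=\sum_{j=0}^{N-1}a_j\,f\circ S_{\zeta_j},\qquad
a_j:=\prod_{i\ne j}\frac{1-\zeta_i}{\zeta_j-\zeta_i}.
\]
The first estimate follows from
\[
\sum_j|a_j|\le\sum_j\frac{(21N)^{N-1}}{j!\,(N-1-j)!}=\frac{(42N)^{N-1}}{(N-1)!}
\le(42e)^N\le e^{5N}.
\]
Now let $x\in B_l(2)$ and $h:=w(x)$, so that $\|h\|\le3$. The curve
$\zeta\mapsto\sigma_\zeta(h)$, $0\le\zeta\le1$, is affine, stays in the closed ball of
radius $3$, and has speed $\nu(h)\|h\|\le6/\mu_N$. By \rff{norms}{3}, the function
$g(\zeta):=f(w^{-1}(\sigma_\zeta(h)))$ satisfies
\[
\|g^{(N)}(\zeta)\|/N!\le(12/T)^N\|f\|_N\le e^{-2N}\|f\|_N .
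\]
We have $g(1)=f(x)$, and $Ef(x)$ is the value at $1$ of the Lagrange interpolation
polynomial of $g$ with nodes $\zeta_j$. Lagrange's remainder formula, applied after
composing with linear functionals, gives the second estimate.
\qed\end{demo}

\subsection{Cutoff functions}\label{cutoff}
Let $G$ be the indicator function of $(-\infty,2]$, let $s^{-2}=32N$, and put
$\chi_{l,N}:=G_s(\|z_l\|^2)$ on $B_l(20)$. We have $\|z_l\|^2\le3/2$ on $B_l(1)$ and
$\|z_l\|^2\ge5/2$ off $B_l(2)$. Hence $0\le\chi_{l,N}\le1$ and
\begin{equation*}\tag{1}
1-\chi_{l,N}\le e^{-8N}\ \text{ on }B_l(1),\qquad
\chi_{l,N}\le e^{-8N}\ \text{ on }B_l(20)\setminus B_l(2).
\end{equation*}
By \rff{norms}{2} we have $\langle\|z_l\|^2\rangle_{x,k}(T/\mu_k)\le c$. Since
$|G_s(y)|\le e^{32N|\on{Im}y|^2}$, Cauchy's inequalities give
\begin{equation*}\tag{2}
\|\chi_{l,N}\|_N\le e^{cN}.
\end{equation*}
By $\tilde\chi_{l,N}:X\to[0,1]$ we denote the discontinuous function which equals
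$\chi_{l,N}$ on $B_l(2)$ and $0$ elsewhere.

\begin{lemma}[Interpolation]\label{interpol}
Let $A\ge1$ and $0<\alpha\le1$. There is a $\rho\ge1$, depending only on $A$, $\alpha$,
and $M$, with the following property. If $f:B_l(1)\to Y$ is smooth with
$\sup\|f\|\le8e^{-\alpha N}$ and $\|f\|_N\le2e^{2AN}$, then
\[
\|(f\circ z_l^{-1})^{(k)}(h)\|\le10\,e^{-\alpha N/2}\rho^kk!M_k
\qquad\text{for }\|h\|<1/2\text{ and }k\ge0.
\]
\end{lemma}

\begin{demo}{Proof}
The mapping $g:=f\circ z_l^{-1}$ is defined for $\|h\|<9/10$. For $k\ge N$ we get from
\rff{norms}{3}
\[
\|g^{(k)}\|/k!\le2e^{2AN}M_k\le2e^{-N}e^{(2A+1)k}M_k .
\]
The case $k=0$ is clear. Let $1\le k<N$ and $b:=e^{-2A-1}$. For a unit vector $v$ and
a unit functional $\xi$ on $Y$ consider $\tau\mapsto\xi(g(h+\tau bv/\mu_N))$ on
$[-1,1]$. It differs by at most $2e^{2AN}b^N=2e^{-N}$ from its Taylor polynomial $P$
of degree $N-1$ at $0$. So $|P|\le10e^{-\alpha N}$ on $[-1,1]$. By Bernstein's
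inequality, for complex $\tau$,
\[
|P(\tau)|\le10e^{-\alpha N}\bigl(|\tau|+\sqrt{1+|\tau|^2}\,\bigr)^N
\le10e^{-\alpha N}e^{N|\tau|}.
\]
Thus the coefficient of $\tau^k$ in $P$ is at most $10e^{-\alpha N}(eN/k)^k$ in
absolute value. Polarization costs a factor $e^k$. With \rff{weights}{1} we obtain
\[
\frac{\|g^{(k)}(h)\|}{k!}\le10e^{-\alpha N}\Bigl(\frac{e^2K}{b}\Bigr)^k
\Bigl(\frac Nk\Bigr)^{(\beta+1)k}M_k .
\]
Finally, $y\le e^y$ for $y=\alpha N/(2(\beta+1)k)$ shows that
\[
(N/k)^{(\beta+1)k}\le\bigl(2(\beta+1)/\alpha\bigr)^{(\beta+1)k}e^{\alpha N/2}.\qed
\]
\end{demo}

\section{The embedding theorem}

\subsection{The gluing step}\label{step}
A {\it system} is a sequence $f=(f_i)$ of smooth mappings $f_i:\Omega_i\to Y$. Its
norms and its {\it mismatch} are
\[
\|f\|_N:=\sup_i\|f_i\|_N,\qquad
\Delta f(x):=\sup\{\|f_i(x)-f_j(x)\|:x\in\Omega_i\cap\Omega_j\}.
\]
For $l\ge1$ and $N\ge N_*$ we define a new system $g=R_{l,N}f$ by
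\[
g_i:=\begin{cases}
f_i+\chi_{l,N}\,(E_{l,N}f_l-f_i)&\text{if }\Omega_i\cap\Omega_l\ne\emptyset,\\
f_i&\text{otherwise.}
\end{cases}
\]
This makes sense by \rff{norms}{1}. By \rf{extension} and \rff{cutoff}{2} there is an
absolute constant $A\ge1$ with
\begin{equation*}\tag{1}
\|g\|_N\le e^{AN}\|f\|_N .
\end{equation*}
We take $A$ so large that also the $H\oplus\R$-valued mappings
$\chi_{l,N}\cdot(z_l,1)$ and $(z_l,1)$ on $B_l(20)$ have norm $\|\quad\|_N$ at most
$e^{AN}$. For all $i$ we have on $\Omega_i$
\begin{equation*}\tag{2}
\bigl\|g_i-(1-\tilde\chi_{l,N})f_i-\tilde\chi_{l,N}f_l\bigr\|\le e^{-2N}\|f\|_N .
\end{equation*}
Indeed, on $B_l(2)$ the left hand side is $\chi_{l,N}\|E_{l,N}f_l-f_l\|$. Off $B_l(2)$
it is at most $e^{-8N}(e^{5N}+1)\|f\|_N$.

Fix an integer $L\ge2A$. Let $\alpha_l:=L^{-2^l}$, and let $\rho_l$ be the constant of
\rf{interpol} for $A$ and $\alpha_l$. Put $O_l:=z_l^{-1}(\{\|h\|<1/2\})$, so that
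$B_l(1/4)\subseteq O_l\subseteq B_l(1)$, and
\[
|f|_l:=\sup\Bigl\{\frac{\|(f\circ z_l^{-1})^{(k)}(h)\|}{\rho_l^k\,k!\,M_k}:
\|h\|<1/2,\ k\ge0\Bigr\}.
\]
The smooth mappings $f:O_l\to Y$ with $|f|_l<\infty$ are $C^M$ and form a Banach space.

\begin{proposition}\label{iteration}
For each $j\ge1$ and $\delta>0$ there exist a $C^M$-mapping $J_j:X\to H\oplus\R$ and a
function $\tilde\chi:X\to[0,1]$ which vanishes off $B_j(2)$ such that:
\begin{enumerate}
\item[(1)] $|J_j|_l<\infty$ for all $l$.
\item[(2)] $|J_j-(z_j,1)|_j\le\delta$.
\item[(3)] $\|J_j-\tilde\chi\cdot(z_j,1)\|\le\delta$ on $X$.
\end{enumerate}
\end{proposition}

It is important that the constants $\rho_l$ in \thetag{1} do not depend on $j$.

\begin{demo}{Proof}
Put $N_n:=L^n$, and note that $\sum_{m\ge n}e^{-N_m}\le2e^{-N_n}$. Let $l(n)$ be the
largest $l$ such that $2^{l-1}$ divides $n$. Then each $l$ occurs as $l(n)$ among any
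$2^l$ consecutive values of $n$. Take a large $n_0$ and write $N:=N_{n_0}$,
$\tilde\chi:=\tilde\chi_{j,N}$, and $F:=\tilde\chi\cdot(z_j,1)$. We start with the
system
\[
f_i^{n_0}:=\begin{cases}
\chi_{j,N}\cdot(z_j,1)&\text{if }\Omega_i\cap\Omega_j\ne\emptyset,\\
0&\text{otherwise,}
\end{cases}
\]
and put $f^n:=R_{l(n),N_n}f^{n-1}$ for $n>n_0$. By \rff{cutoff}{1} we have
$\|f_i^{n_0}-F\|\le e^{-N}/2$ on $\Omega_i$ for all $i$. So $\Delta f^{n_0}\le e^{-N}$.

\smallskip\noindent
{\it Growth.} We have
\begin{equation*}\tag{4}
\|f^n\|_{N_n}\le e^{2AN_n}\qquad\text{for }n\ge n_0.
\end{equation*}
This holds for $n_0$. Since $2AN_{n-1}\le N_n$, it propagates by \rff{step}{1}.
For the same reason \rff{step}{2} gives, with $\tilde\chi_n:=\tilde\chi_{l(n),N_n}$,
\begin{equation*}\tag{5}
\bigl\|f_i^n-(1-\tilde\chi_n)f_i^{n-1}-\tilde\chi_nf_{l(n)}^{n-1}\bigr\|\le e^{-N_n}
\qquad\text{on }\Omega_i .
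\end{equation*}
So, up to summable errors, each step forms convex combinations of values at the same
point. In particular
\begin{equation*}\tag{6}
\|f_i^n-F\|\le3e^{-N}\qquad\text{on }\Omega_i,\text{ for all $i$ and }n .
\end{equation*}

\smallskip\noindent
{\it Mismatch.} By \thetag{5},
\[
\Delta f^n\le(1-\tilde\chi_n)\,\Delta f^{n-1}+2e^{-N_n}.
\]
Hence $\Delta f^n\le1$ for all $n$. Fix $l$. If $m>n_0$ and $l(m)=l$, then
$\Delta f^m\le3e^{-N_m}$ on $B_l(1)$, by \rff{cutoff}{1}. The same bound holds for
$m=n_0$. In both cases $\Delta f^{n-1}\le7e^{-N_m}$ on $B_l(1)$ for all $n>m$. For each
$n>n_0$ there is such an $m$ with $n-2^l\le m<n$, and then $N_m\ge\alpha_lN_n$. Using
\thetag{5} once more, we get
\begin{equation*}\tag{7}
\Delta f^{n-1}\le7e^{-\alpha_lN_n},\qquad
\|f_l^n-f_l^{n-1}\|\le8e^{-\alpha_lN_n}\qquad\text{on }B_l(1).
\end{equation*}

\smallskip\noindent
{\it Convergence.} By \thetag{4} and \thetag{7}, lemma \rf{interpol} yields
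\[
|f_l^n-f_l^{n-1}|_l\le10\,e^{-\alpha_lN_n/2}.
\]
Also $|f_l^{n_0}|_l<\infty$, by \rff{norms}{3}. So $f_l^n$ converges in the norm
$|\quad|_l$. By \thetag{7} the limits agree on the intersections $O_l\cap O_i$. They
define a $C^M$-mapping $J_j$ on $X$ which satisfies \thetag{1}.

Lemma \rf{interpol} applies also to
$f_j^{n_0}-(z_j,1)=(\chi_{j,N}-1)\cdot(z_j,1)$ on $B_j(1)$. Therefore
\[
|J_j-(z_j,1)|_j\le10\sum_{n\ge n_0}e^{-\alpha_jN_n/2}.
\]
This and \thetag{6} give \thetag{2} and \thetag{3} if $n_0$ is large enough.
\qed\end{demo}

\begin{theorem}[Embedding]\label{embedding}
Every $C^M$ Hilbert manifold $X$ admits a $C^M$-mapping $J:X\to H$ which is an
immersion and a homeomorphism onto its image.
\end{theorem}

\begin{demo}{Proof}
Take $J_j$ from \rf{iteration} with $\delta:=1/(100\rho_jM_1)$. Put
$c_j:=2^{-j}/(1+\max_{l\le j}|J_j|_l)$ and
\[
J:=(c_jJ_j)_j:X\to\ell^2(H\oplus\R)\cong H .
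\]
For each $l$ we have $\sum_jc_j|J_j|_l<\infty$. So $J$ is $C^M$. By \rff{iteration}{2},
the first component of $J_j\circ z_j^{-1}$ differs from the identity of the ball
$\{\|h\|<1/2\}$ by a $\frac1{100}$-Lipschitz mapping. Hence $dJ$ is bounded below at
each point, and $J_j$ is a topological embedding on $O_j$.

Suppose that $J(y_n)\to J(x)$, and choose $j$ with $x\in B_j(1/4)$. By
\rff{iteration}{2} and \rff{iteration}{3}, for large $n$,
\[
\|\tilde\chi(y_n)\cdot(z_j(y_n),1)-(z_j(x),1)\|\le3/100 .
\]
So $\tilde\chi(y_n)\ge97/100$, which forces $y_n\in B_j(2)$, and then
$\|z_j(y_n)\|<1/2$. Thus $y_n\in O_j$ for large $n$, and $y_n\to x$. Taking constant
sequences shows also that $J$ is injective.
\qed\end{demo}

\section{Classification of analytic and quasianalytic Hilbert manifolds}

Recall that $M$ is any weight sequence of moderate growth. The choice $M_k=1$ gives
the real analytic case of each of the following results.

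\begin{theorem}[Approximation]\label{approx}
For every $C^M$ Hilbert manifold $X$ and every Banach space $Y$, the $C^M$-mappings
are dense in $C^\infty(X,Y)$ for the fine $C^1$-topology.
\end{theorem}

\begin{demo}{Proof}
Let $F$ and $\ep$ be given, and let $J$ be as in \rf{embedding}. Then $J(X)$ is a
smooth submanifold of $H$. So $F\circ J^{-1}$ extends smoothly to a neighbourhood in
$H$ of each point of $J(X)$. A partition of unity on the union $W$ of these
neighbourhoods gives a smooth $\hat F:W\to Y$ with $\hat F\circ J=F$. In the same way
we find a continuous $\hat\ep:W\to(0,\infty)$ with
$(1+\|dJ\|)\,\hat\ep\circ J\le\ep$. By \rf{whitney} there is a real analytic
$\Gamma:W\to Y$ with $\|\Gamma-\hat F\|+\|d\Gamma-d\hat F\|\le\hat\ep$. Then
$\Gamma\circ J$ is $C^M$ and approximates $F$ as required.
\qed\end{demo}

\begin{theorem}[Open embedding]\label{open}
Every $C^M$ Hilbert manifold $X$ is $C^M$-diffeomorphic to an open subset of $H$.
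More precisely, every smooth diffeomorphism from $X$ onto an open set $U\subseteq H$
is homotopic to a $C^M$-diffeomorphism $X\to U$, which can be chosen arbitrarily close
to it in the fine $C^1$-topology. Moreover, $X$ is $C^M$-diffeomorphic to a closed real
analytic submanifold of $H$.
\end{theorem}

\begin{demo}{Proof}
A smooth diffeomorphism $\Theta:X\to U$ exists by \rff{smooth}{1}. By \rf{approx} we can
approximate it by a $C^M$-mapping $\tilde\Theta$, so closely that \rf{diffeo} applies to
$\tilde\Theta\circ\Theta^{-1}$. Then $\tilde\Theta$ is a diffeomorphism onto $U$ which is
homotopic to $\Theta$. Its inverse is $C^M$ by the inverse function theorem.

Let $\delta$ be as in \rf{diffeo}. By a partition of unity and \rf{whitney} there is a
real analytic function on $U$ which is larger than $1/\delta$. Its graph is closed in
$H\oplus\R\cong H$.
\qed\end{demo}

In particular, $X$ is $C^M$-parallelizable and has a $C^M$ Riemann metric, and its
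$C^M$-structure is induced by a real analytic one. The theorem applies, for instance,
to every separable infinite dimensional Hilbert--Lie group with its real analytic
structure.

\begin{corollary}[Classification]\label{class}
Every homotopy equivalence between $C^M$ Hilbert manifolds is homotopic to a
$C^M$-diffeomorphism. Every topological Hilbert manifold carries a $C^M$-structure,
which is unique up to $C^M$-diffeomorphism.
\end{corollary}

\begin{demo}{Proof}
By \rf{open} we may assume that the target of the homotopy equivalence is open in $H$.
Apply \rff{smooth}{2} and then \rf{open} again. Uniqueness is a special case, and
existence follows from \rff{smooth}{3}.
\qed\end{demo}

\begin{corollary}\label{sections}
Let $X$ and $Z$ be $C^M$ Hilbert manifolds.
\begin{enumerate}
\item[(1)] If a $C^M$-mapping $p:Z\to X$ has a smooth section, then it has a
$C^M$-section.
\item[(2)] The additive Cousin problem is solvable on $X$: for every open cover
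$(V_i)$ and every cocycle $g_{ij}\in C^M(V_i\cap V_j,\R)$ there are
$g_i\in C^M(V_i,\R)$ with $g_{ij}=g_i-g_j$.
\item[(3)] If $X$ is real analytic, then $H^q(X,\mathcal A^E)=0$ for all $q\ge1$, where
$\mathcal A^E$ is the sheaf of real analytic sections of any real analytic Banach
vector bundle $E$ over $X$.
\end{enumerate}
\end{corollary}

\begin{demo}{Proof}
\thetag{1} By \rf{open} we may assume that $X$ and $Z$ are open in $H$. Approximate the
smooth section by a real analytic mapping $s$, using \rf{whitney}. If the approximation
is fine enough, then $s(X)\subseteq Z$ and \rf{diffeo} applies to $p\circ s$. Then
$s\circ(p\circ s)^{-1}$ is a $C^M$-section.

\thetag{2} Glue the sets $V_i\times\R$ by the translations $g_{ij}$. This gives an affine
line bundle $Z\to X$. By a smooth partition of unity it has a smooth section. So $Z$ is
homeomorphic to $X\times\R$ and is a $C^M$ Hilbert manifold. Now apply \thetag{1}.

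\thetag{3} Patyi and Simon \cite{PS} proved this vanishing for closed split real
analytic submanifolds of open subsets of Banach spaces with an unconditional basis.
By \rf{open} their theorem applies to $X$.
\qed\end{demo}

\subsection{Example}\label{example}
Let $S$ be the shift on the nuclear Fr\'echet space $\R^{\mathbb Z}$. Let $X$ be the
quotient of $\R\times\R^{\mathbb Z}$ by the group generated by
$(t,x)\mapsto(t+1,Sx)$. This is a separable metrizable real analytic manifold.
{\it If $M$ is quasianalytic, then every $C^M$-function on $X$ depends on $t$ alone.
So $X$ has no $C^M$-embedding into any locally convex space.}
About $C^M$-functions on a Fr\'echet space we use only that they are smooth and that
their restrictions to finite dimensional affine subspaces are $C^M$.

\begin{demo}{Proof}
Lift the function to $f$ on $\R\times\R^{\mathbb Z}$. The mapping
$(p,v)\mapsto df(p)v$ is continuous. So there is a $0$-neighbourhood $V$ with
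$|df(p)v|\le1$ for $p,v\in V$. For large $|n|$ the set $V$ contains the $n$-th
coordinate axis, and then $\partial f/\partial x_n=0$ on $V$. The class $C^M$ is stable
under derivations, by moderate growth. So quasianalyticity along the lines through $0$
shows that these derivatives vanish everywhere. By invariance under the shift,
$\partial f/\partial x_n=0$ for all $n$. The finitely supported sequences are dense,
so $f$ does not depend on $x$.
\qed\end{demo}

\begin{thebibliography}{99}

\bibitem{AFK}
D.~Azagra, R.~Fry, and L.~Keener, \emph{Real analytic approximation of Lipschitz
functions on Hilbert space and other Banach spaces}, J. Funct. Anal. \textbf{262}
(2012), 124--166.

\bibitem{BR}
G.~Belitskii and V.~Rayskin, \emph{A new method of extension of local maps of Banach
spaces. Applications and examples}, Contemp. Math. \textbf{733}, Amer. Math. Soc., 2019.

\bibitem{BK}
D.~Burghelea and N.~H. Kuiper, \emph{Hilbert manifolds}, Ann. of Math. (2)
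\textbf{90} (1969), 379--417.

\bibitem{EE}
J.~Eells and K.~D. Elworthy, \emph{Open embeddings of certain Banach manifolds},
Ann. of Math. (2) \textbf{91} (1970), 465--485.

\bibitem{Grauert}
H.~Grauert, \emph{On Levi's problem and the imbedding of real-analytic manifolds},
Ann. of Math. (2) \textbf{68} (1958), 460--472.

\bibitem{Henderson}
D.~W. Henderson, \emph{Infinite-dimensional manifolds are open subsets of Hilbert
space}, Topology \textbf{9} (1970), 25--33.

\bibitem{Hestenes}
M.~R. Hestenes, \emph{Extension of the range of a differentiable function},
Duke Math. J. \textbf{8} (1941), 183--192.

\bibitem{KMR}
A.~Kriegl, P.~W. Michor, and A.~Rainer, \emph{The convenient setting for quasianalytic
Denjoy--Carleman differentiable mappings}, J. Funct. Anal. \textbf{261} (2011),
1799--1834.

\bibitem{Kurzweil}
J.~Kurzweil, \emph{On approximation in real Banach spaces}, Studia Math. \textbf{14}
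(1954), 214--231.

\bibitem{Lempert}
L.~Lempert, \emph{The Dolbeault complex in infinite dimensions. III. Sheaf cohomology
in Banach spaces}, Invent. Math. \textbf{142} (2000), 579--603.

\bibitem{Morrey}
C.~B. Morrey, \emph{The analytic embedding of abstract real-analytic manifolds},
Ann. of Math. (2) \textbf{68} (1958), 159--201.

\bibitem{Moulis68}
N.~Moulis, \emph{Sur les vari\'et\'es hilbertiennes et les fonctions non
d\'eg\'en\'er\'ees}, Indag. Math. \textbf{30} (1968), 497--511.

\bibitem{Moulis71}
N.~Moulis, \emph{Approximation de fonctions diff\'erentiables sur certains espaces de
Banach}, Ann. Inst. Fourier (Grenoble) \textbf{21} (1971), no.~4, 293--345.

\bibitem{NS}
A.~S. Nemirovski\u{\i} and S.~M. Semenov, \emph{On polynomial approximation of
functions on Hilbert space}, Mat. Sb. (N.S.) \textbf{92(134)} (1973), 257--281.

\bibitem{PS}
I.~Patyi and S.~Simon, \emph{On real analytic Banach manifolds}, arXiv preprint.

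\bibitem{Wang}
Z.~Wang, \emph{Whitney-type real-analytic approximation on Banach spaces I: The $C^0$
and $C^1$ cases}, arXiv:2611.12181.

\bibitem{Whitney}
H.~Whitney, \emph{Analytic extensions of differentiable functions defined in closed
sets}, Trans. Amer. Math. Soc. \textbf{36} (1934), 63--89.

\bibitem{Yamanaka}
T.~Yamanaka, \emph{Inverse map theorem in the ultra-$F$-differentiable class},
Proc. Japan Acad. Ser. A Math. Sci. \textbf{65} (1989), 199--202.

\end{thebibliography}

\end{document}
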